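\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\LG}{{}^LG}
\newcommand{\LQ}{{}^LQ}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\LL}{\mathbb L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\pH}{{}^pH}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
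\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ss}{SS}

\title{A Microlocal Realization of Arthur's Functoriality for Unipotent Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To every unramified homomorphism $\LQ\times\SL_2\to\LG$ that is injective on $Q^\vee$ and bounded on the Weil group, we attach a sequence of functors from unipotent representations of the $p$-adic group $Q$ to those of $G$. When an explicit local $L$-factor of an irreducible representation has no pole at $1$, we show that the higher functors vanish on it and that its image is semisimple. In this range the functor carries microlocal packets to microlocal packets. In particular it carries tempered $L$-packets to microlocal $A$-packets, and every unipotent microlocal $A$-packet of an unramified group arises in this way. We also compute the Euler characteristic of the functors on all standard representations.

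The Fourier transform of the construction is a $p$-adic counterpart of cohomological induction. It produces every unipotent microlocal $A$-packet from an anti-tempered packet of the centralizer of the Deligne $\SL_2$.

Finally, for simple adjoint groups, we determine how Aubert--Zelevinsky duality acts on the representations of the component group attached to the members of an $A$-packet.
\end{abstract}

\maketitle

\section{Introduction}

Arthur's conjectures \cite{Ar} predict that a homomorphism
\begin{equation}\label{eq:iota}
\iota:\LQ\times\SL_2(\mathbb C)\longrightarrow\LG
\end{equation}
transfers each tempered $L$-packet of $Q$ to an $A$-packet of $G$. For a few $\iota$ this transfer is carried out by a construction on representations. The main example is the theta correspondence, through a conjecture of Adams \cite{Ad} studied by M\oe glin \cite{Moe} and Baki\'c--Hanzer \cite{BH}. Real groups have a second mechanism, cohomological induction. It produces the packets of Adams--Johnson \cite{AJ}. Together with parabolic induction it reduces every real $A$-packet to one with unipotent parameter, by the Jordan decomposition of Adams--Ionov--Mason-Brown--Vogan \cite{AIMV}.

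For a general $p$-adic group neither mechanism is available. The microlocal $A$-packets of \cite{Vo,CFMMX} are defined by multiplicities in characteristic cycles, and this definition does not relate them to the representations of a smaller group. In this paper we construct both mechanisms for unipotent representations, uniformly in $G$ and $\iota$.

\subsection{Parameters and Packets}
Let $G$ be an unramified connected reductive group over a non-archimedean local field with Weil group $W$ and residue field of order $q$. We follow the conventions of Antor--Okada \cite{AO}. A unipotent $L$-parameter is a pair $\phi=(s,N)$ with $s\in G^\vee\Fr$ semisimple and $\Ad(s)N=q^{-1}N$. The irreducible unipotent representations of the pure inner forms of $G$ are the $\pi(\phi,\rho)$, where $\rho$ is an irreducible representation of the component group $A_\phi$. Let $\Rep_s(G)$ be the direct sum, over the pure inner forms, of the categories of finite length unipotent representations with infinitesimal parameter $s$.

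Each irreducible $\pi\in\Rep_s(G)$ corresponds to a simple perverse sheaf on the $q^{-1}$-eigenspace of $\Ad(s)$. Let $m_\phi(\pi)$ be the multiplicity, in its characteristic cycle, of the conormal bundle to the orbit of $N$. We regard the microlocal packet of $\phi$ as the semisimple representation
\[
\Pi^{mic}_\phi=\bigoplus_\pi \pi^{\oplus m_\phi(\pi)}.
\]
Suppose $\phi=\phi_\psi$ for an $A$-parameter $\psi:W\times\SL_2\times\SL_2\to\LG$ that is unipotent, meaning trivial on inertia. Then $m_\phi(\pi)$ is the dimension of a representation $\rho_\psi(\pi)$ of the component group $A_\psi$, recalled in Section \ref{sec:notation}. We call the first $\SL_2$ the Deligne factor and the second the Arthur factor. Put
\begin{equation}\label{eq:chi}
U_{a,b}=\Hom_{W\times\SL_2\times\SL_2}(\mathrm{Sym}^a\boxtimes\mathrm{Sym}^b,\g^\vee),\qquad
\chi_\psi=\prod_{a,b\ \mathrm{odd}}\det U_{a,b}.
\end{equation}
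The spaces in the product are orthogonal, so $\chi_\psi$ is a character of $A_\psi$ of order at most $2$.

\subsection{The Transfer Functors}
Let $Q$ be another unramified connected reductive group. Let $\iota$ in \eqref{eq:iota} be unramified, injective on $Q^\vee$, and bounded on $W$. Decompose
\[
\g^\vee=\fq^\vee\oplus\bigoplus_{a\ge0}U_a\boxtimes\mathrm{Sym}^a
\]
under $\LQ\times\SL_2$. Put $d=\mathrm{diag}(q^{-1/2},q^{1/2})$. For a parameter $\phi=(t,N)$ of $Q$, put $s=\iota(t,d)$ and $\iota\phi=(s,N)$, and define
\begin{equation}\label{eq:L}
L_\iota(z,\phi)=\prod_{a\ge0}L\bigl(z+\tfrac a2,\phi,U_a\bigr)
=\prod_{a\ge 0}\det\bigl(1-q^{-z-a/2}\,t\mid U_a^N\bigr)^{-1}.
\end{equation}
We call $\phi$, and each $\pi(\phi,\rho)$, \emph{fair} if $L_\iota(z,\phi)$ has no pole at $z=1$. Tempered parameters are fair.

\begin{theoremintro}[Section \ref{sec:proofA}]\label{thm:A}
There are functors $\Theta^i:\Rep_t(Q)\to\Rep_s(G)$, $i\ge0$, which form a $\delta$-functor, vanish for large $i$, and have the following properties.
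\begin{enumerate}
\item If $\pi$ is irreducible and fair, then $\Theta^i(\pi)=0$ for $i>0$ and $\Theta^0(\pi)$ is semisimple.
\item If $\phi$ is fair, then so is every constituent of $\Pi_\phi^{mic}$, and
\[
\Theta^0(\Pi^{mic}_\phi)\cong\Pi^{mic}_{\iota\phi}.
\]
\item Let $\phi$ be tempered, and put $\psi(w,g_1,g_2)=\iota(\phi(w,g_1),g_2)$. For $\rho\in\Irr(A_\phi)$,
\[
\Theta^0(\pi(\phi,\rho))\cong\bigoplus_\pi\pi\otimes\Hom_{A_\phi}\bigl(\rho,\rho_\psi(\pi)\otimes\chi_\psi\bigr).
\]
\item Let $\Ind_{M_Q}^Q\tau$ be any standard representation in $\Rep_t(Q)$. Let $\nu\in Q^\vee$ be its Langlands exponent, so that ${}^LM_Q$ is the centralizer of $\nu$. Let ${}^LM$ be the centralizer of $\nu$ in $\LG$, and let $\Theta_M^i$ be the functors for ${}^LM_Q\times\SL_2\to{}^LM$. Then $\tau$ is fair for this homomorphism, and in the Grothendieck group
\[
\sum_i(-1)^i\bigl[\Theta^i(\Ind_{M_Q}^Q\tau)\bigr]=\bigl[\Ind_M^G\Theta^0_M(\tau)\bigr].
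\]
\end{enumerate}
\end{theoremintro}

Every unipotent $A$-parameter of $G$ occurs in (3), with $Q^\vee$ the connected centralizer of the Arthur factor (Lemma \ref{lem:factor}). Part (2) also applies to non-tempered $A$-packets of $Q$ with fair $L$-parameter, where it has the form of the Adams conjecture. Part (4) needs no fairness hypothesis, and determines the Euler characteristic of $\Theta^\bullet$ on all of $\Rep_t(Q)$.

We obtain $\Theta^i$ as the Fourier transform of functors $\cR^i:\Rep_t(Q)\to\Rep_s(G)$, for which the $\SL_2$ in \eqref{eq:iota} plays the role of the Deligne factor. These give a $p$-adic Jordan decomposition.

\begin{theoremintro}[Section \ref{sec:proofA}]\label{thm:B}
Let $\psi$ be a unipotent $A$-parameter of $G$, and let $Q^\vee$ be the connected centralizer of its Deligne factor. Write $\psi(w,g_1,g_2)=\iota(\psi_Q(w,1,g_2),g_1)$, where $\psi_Q$ is trivial on the Deligne factor. The microlocal packet of $\psi_Q$ consists of one representation $\pi_\rho$ for each $\rho\in\Irr(A_{\psi_Q})$, with $\rho_{\psi_Q}(\pi_\rho)=\rho$. We have $\cR^i(\pi_\rho)=0$ for $i>0$, and
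\[
\cR^0(\pi_\rho)\cong\bigoplus_\pi\pi\otimes\Hom_{A_{\psi_Q}}(\rho,\rho_\psi(\pi)).
\]
\end{theoremintro}

The character $\chi_\psi$ appears in Theorem \ref{thm:A} and not in Theorem \ref{thm:B}. It comes from the Fourier transform, and it gives the following refinement of Hiraga's conjecture \cite{Hi}. Write $\psi^t$ for $\psi$ with its two $\SL_2$ factors exchanged, and $\hat\pi$ for the irreducible Aubert--Zelevinsky dual of $\pi$.

\begin{theoremintro}[Section \ref{sec:hiraga}]\label{thm:C}
Let $G$ be simple, adjoint and unramified. For every unipotent $A$-parameter $\psi$ and every irreducible unipotent representation $\pi$ of an inner form of $G$ with the infinitesimal parameter of $\psi$,
\[
\rho_{\psi^t}(\hat\pi)\cong\rho_\psi(\pi)\otimes\chi_\psi .
\]
\end{theoremintro}

Our starting point is the work of Antor--Okada \cite{AO}. Building on Evens--Mirkovi\'c \cite{EM}, they describe Aubert--Zelevinsky duality by the Fourier transform. They deduce that it exchanges the sets underlying the packets of $\psi$ and $\psi^t$ when $G$ is split. Ciubotaru--Okada \cite{CO} use this symmetry to characterize the virtual character of an $A$-packet and to compute it in exceptional types. Comparisons with endoscopic packets are in \cite{CO,CHLLRXS}. These results concern sets and characters.

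The closest constructions of representations are for classical groups. Hazeltine \cite{Ha} extends the Adams conjecture to microlocal packets and gives evidence for it. Deng--Huang--Xu--Zhao \cite{DHXZ} relate $p$-adic packets to those of real unitary groups. The slice we use, and the shape of \eqref{eq:L}, are familiar from the Whittaker induction of Ben-Zvi--Sakellaridis--Venkatesh \cite{BZSV}.

We treat only unipotent representations. We do not address unitarity, we do not claim that $\Theta^0(\pi)$ is irreducible or non-zero, and we do not compare $\Theta^0$ with the theta correspondence. The construction uses an auxiliary large prime. The values given by the theorems are independent of that prime, but we have not proved this for the functors themselves.

\subsection{Proof Outline}
The category $\Rep_s(G)$ is a category of modules over the Ext-algebra of the simple perverse sheaves. So a functor on sheaves from $G$ to $Q$ gives, once weights are taken into account, functors on representations from $Q$ to $G$. We restrict sheaves to a Slodowy slice and integrate along a linear projection onto the parameter space of $Q$.

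This projection is not proper, so there are two integrals $\Psi_!$ and $\Psi_*$. The main step, in Section \ref{sec:slice}, shows that their difference has no fair covector in its singular support. A pole of \eqref{eq:L} is what allows critical points to escape to infinity. The two integrals obey opposite bounds on perverse degrees and on weights, so their fair constituents lie in a single degree and weight. This gives vanishing and semisimplicity. This use of opposite bounds is classical for the Fourier--Deligne transform and for Whittaker averaging \cite{BBM}. Standard representations are handled by hyperbolic localization. The character $\chi_\psi$ is computed by a fixed point argument modelled on \cite[Chapter 25]{ABV}.

\section{Notation}\label{sec:notation}

We regard $\LG$ as a complex algebraic group with finitely many components, and we fix the trace form of a faithful representation on $\g^\vee$. A \emph{graded datum} $(\mathbf G,s)$ consists of a connected reductive subgroup $\mathbf G\subset\LG$ and a semisimple element $s\in\LG$ normalizing it. Let $\g_k$ be the $q^{-k}$-eigenspace of $\Ad(s)$ on the Lie algebra $\g$ of $\mathbf G$, and put
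\[
H=Z_{\mathbf G}(s),\qquad V=\g_1,\qquad V^*=\g_{-1},\qquad
\Lambda=\{(x,\xi)\in V\times V^*:[x,\xi]=0\}.
\]
Replacing $s$ by $s^{-1}$ exchanges $V$ and $V^*$. The group $H$ has finitely many orbits on $V$, and scalars act on $V$ through the connected center of $H$. The variety $\Lambda$ is the union of the conormal bundles $T^*_CV$ of the orbits. A point of $\Lambda$ is \emph{regular} if it lies in the closure of only one of them. This notion is symmetric in $V$ and $V^*$.

Let $(x,\xi)$ be regular, let $C=Hx$, and let $Y$ be a normal slice to $C$ at $x$. The microlocal stalk of an $H$-equivariant perverse sheaf $F$ is its normal Morse group
\[
\mu_{x,\xi}(F)=H^{-\dim C}\bigl(R\Gamma_{\re\xi\ge0}(F|_Y)\bigr)_x .
\]
We use the following standard facts \cite{GM,KS,Bry}.
\begin{enumerate}
\item[(M1)] The functor $\mu_{x,\xi}$ is exact, and $\dim\mu_{x,\xi}(F)$ is the multiplicity $m_C(F)$ of $T^*_CV$ in the characteristic cycle. The stabilizer of $(x,\xi)$ acts through its component group. Rescaling $x$ or $\xi$ does not change this representation.
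\item[(M2)] Let $K$ be a complex constructible along the orbits. Let $u$ be holomorphic near $x$ with $u(x)=0$, and suppose that the graph of $du$ meets $\Lambda$ transversally at $(x,\xi)$. Then $H^n(R\Gamma_{\re u\ge0}K)_x$ has dimension $m_C(\pH^nK)$. The same holds for any complex Whitney stratification.
\item[(M3)] The singular support $\Ss(K)$ is the union of the singular supports of the simple constituents of the $\pH^nK$.
\item[(M4)] The Fourier transform $F\mapsto\check F$, shifted to be perverse exact, is an equivalence $D^b_H(V)\to D^b_H(V^*)$. It preserves characteristic cycles under $T^*V\cong T^*V^*$.
\end{enumerate}

An $A$-parameter $\psi$ gives two commuting triples $(e_i,h_i,f_i)$ and the element $s=\psi(\Fr,d,d)$. The point $(e_1,f_2)$ is regular \cite[Proposition 6.6.1]{CFMMX}. If $\pi$ corresponds to $F$, we put $\rho_\psi(\pi)=\mu_{e_1,f_2}(F)$.

We write $[X:Y]$ for the multiplicity of a simple object $Y$ in $X$. For graded objects and semisimple complexes we count all shifts.

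\section{Sheaves and Modules}

\subsection{Ext-Algebras}
Let $\LL$ be the direct sum of the simple $H$-equivariant perverse sheaves on $V$, and put $R=\Ext^*_H(\LL,\LL)$. Let $\Mod(R)$ be the category of finite-dimensional left $R$-modules on which $R^{>0}$ acts nilpotently. It has one simple object $L_F$ for each simple summand $F$ of $\LL$.

The next theorem is our input from the local Langlands correspondence. It combines the unipotent correspondence, and its compatibility with parabolic induction, with the geometric description of completed graded Hecke algebras. Write $I(\phi,\rho)$ for the standard representation with Langlands quotient $\pi(\phi,\rho)$.

\begin{theorem}[\cite{Lu1,So1,So2}]\label{thm:llc}
For the datum $(G^\vee,s)$ there is an equivalence $\Rep_s(G)\simeq\Mod(R)$. It sends $\pi_F:=\pi(\phi,\rho)$ to $L_F$, where $F=\mathrm{IC}(HN,\rho)$. For every simple $F$ we have
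\[
[I(\phi,\rho):\pi_F]=[H^*(F)_N:\rho].
\]
If $(\phi,\rho')$ is an enhanced parameter of a Levi subgroup $M$, then
\[
[\Ind_M^GI(\phi,\rho')]=\sum_\rho[\rho:\rho']\,[I(\phi,\rho)],
\]
where $[\rho:\rho']$ is the multiplicity of $\rho'$ in the restriction of $\rho$.
\end{theorem}

Some references dualize all local systems, which changes none of our statements. By (M4), the Fourier transform gives an exact equivalence $\mathsf F$ between the module categories of $(\mathbf G,s)$ and $(\mathbf G,s^{-1})$, with $\mathsf F(L_F)=L_{\check F}$.

\subsection{Weights}\label{sec:weights}
To speak of weights we reduce modulo a large prime and use $\ell$-adic sheaves, as in \cite[\S6.1]{BBD}. This preserves $R$. It also preserves the perverse constituents of the finitely many complexes that we build from $\LL$ by direct and inverse images. So statements about these constituents can be proved over $\mathbb C$.

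We use the graded sheaves of Ho--Li \cite{HL}. To an Artin stack of finite type they attach a stable category $D_{gr}$, which has the six functors, a bounded weight structure, and a functor to ordinary constructible complexes compatible with the six functors. Morphisms in $D_{gr}$ are the weight zero parts of ordinary morphism spaces. For a representable map $f$, the functors $f^*,f_!$ preserve weights $\le0$ and $f^!,f_*$ preserve weights $\ge0$.

Lift each simple perverse sheaf to weight zero, and let $\{1\}$ be the weight-preserving lift of $[1]$. Let $\cP$ be the additive category formed by the sums of the objects $F\{k\}$, with $F$ simple.

\begin{lemma}\label{lem:graded}
We have $\Hom(F,F'\{k\})=\Ext^k_H(F,F')$, and the weight complex functor $D_{gr}(V/H)\to K^b(\cP)$ is an equivalence. Objects of weight $\le0$ (resp.\ $\ge0$) correspond to complexes in degrees $\ge0$ (resp.\ $\le0$).
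\end{lemma}
\begin{proof}
Every orbit has a transverse slice with a contracting $\mathbb G_m$-action (see Section \ref{sec:slice}), so the simple sheaves have pure stalks and costalks. The classifying spaces of the stabilizers have pure cohomology. Filtering by orbits shows that $\Ext^k_H(F,F')$ is pure of weight $k$; compare \cite{Lu2}. Hence $\Hom(F,F'\{k\}[j])$ vanishes for $j\neq0$ and is $\Ext^k_H(F,F')$ for $j=0$. The weight complex functor \cite{Bo,Sos} is therefore fully faithful on the generators and their shifts, so it is an equivalence. The last assertion holds because $F\{k\}[-j]$ has weight $-j$.
\end{proof}

Every object $X$ of $K^b(\cP)$ is represented by a \emph{minimal} complex $X^\bullet$, in which no component of the differential is an isomorphism.

\begin{lemma}\label{lem:minimal}
The multiplicity $[\pH^nX:F]$ is the total number of summands $F\{k\}$ of the terms $X^j$ with $j-k=n$.
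\end{lemma}
\begin{proof}
Each non-zero component of the differential raises $k$ by at least $1$. So the summands with $j-k\le n$ form a subcomplex. The $n$-th successive quotient is an iterated extension of simple perverse sheaves shifted by $[-n]$. The filtration is therefore the perverse filtration.
\end{proof}

\subsection{Hyperbolic Restriction}
A cocharacter $\lambda$ of $H$ gives maps $V\xleftarrow{i}V_{\ge0}\xrightarrow{r}V^\lambda$, where $V_{\ge 0}$ is the sum of the non-negative weight spaces. Put $\Res=r_!i^*$. This functor preserves purity and semisimplicity \cite{Br}. Up to shift it commutes with the Fourier transform and with smooth equivariant pullback. It also commutes with the vanishing cycles of a $\lambda$-invariant function \cite{Ri}.

\begin{lemma}\label{lem:res}
Let ${}^LM$ be the centralizer of $\lambda$ in $\LG$. For simple $F$ on $V$ and simple $F'$ on $V^\lambda$, we have $[\Res F:F']=[\Ind_M^G\pi_{F'}:\pi_F]$.
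\end{lemma}
\begin{proof}
Let $N\in V^\lambda$. By purity, the $\lambda$-equivariant stalks of $F$ and $\Res F$ at $N$ are free over $H^*(B\mathbb G_m)$. They become isomorphic after localization. So $H^*(F)_N$ and $H^*(\Res F)_N$ agree as ungraded representations of the component group for $M$. By Theorem \ref{thm:llc}, this says that
\[
[\Ind_M^GX:\pi_F]=\sum_{F'}[\Res F:F']\,[X:\pi_{F'}]
\]
for every standard representation $X$ of $M$. These span the Grothendieck group.
\end{proof}

\subsection{The Fourier Transform on Microlocal Stalks}

\begin{proposition}\label{prop:fourier}
Let $(x,\xi)$ be regular, and let $g\in H$ be an element of finite order fixing it. Put $\delta(g)=\dim[\g_0^g,x]+\dim[\g_0^g,\xi]-\dim V^g$. For every equivariant perverse sheaf $F$,
\[
\tr\bigl(g,\mu_{\xi,x}(\check F)\bigr)=(-1)^{\delta(1)-\delta(g)}\tr\bigl(g,\mu_{x,\xi}(F)\bigr).
\]
\end{proposition}
\begin{proof}
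The space $V^g$ belongs to the graded datum $(Z_{\mathbf G}(g)^\circ,s)$, whose conormal variety is $\Lambda^g$. Near $x$, the set $Hx\cap V^g$ is smooth with tangent space $[\g_0^g,x]$, so it is a single orbit there. Hence $(x,\xi)$ is also regular in $\Lambda^g$.

For a function $u$ on $V^g$ that is constant on orbits, put
\[
n_{x,\xi}(u)=u(x)-\int_{\mathrm{Lk}}u\,d\chi,\qquad
u^\wedge(w)=\int_{\re\langle v,w\rangle\le0}u(v)\,d\chi .
\]
Here $\mathrm{Lk}$ is the complex link at $(x,\xi)$ in $V^g$, and $\chi$ is the Euler characteristic with compact supports. We have
\begin{equation}\label{eq:euler}
n_{\xi,x}(u^\wedge)=(-1)^{\delta(g)}n_{x,\xi}(u).
\end{equation}
Indeed, this is (M4) when $u$ is the Euler characteristic function of a perverse sheaf, and such functions span.

Now take $u(v)=\sum_i(-1)^i\tr(g,H^i(F)_v)$. On a $g$-stable semialgebraic subset of $V$, the Lefschetz number of $g$ on compactly supported cohomology with coefficients in $F$ is the integral of $u$ over the fixed locus. This follows from an equivariant triangulation. Apply it to the complex link in a $g$-stable normal slice, and to the half-spaces that compute the stalks of $\check F$. We get
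\begin{align*}
\tr(g,\mu_{x,\xi}(F))&=(-1)^{\dim Hx}\,n_{x,\xi}(u),\\
\tr(g,\mu_{\xi,x}(\check F))&=(-1)^{\dim H\xi+\dim V}\,n_{\xi,x}(u^\wedge).
\end{align*}
Combining these with \eqref{eq:euler} proves the claim.
\end{proof}

\begin{corollary}\label{cor:fourier}
\begin{enumerate}
\item If $\xi$ lies in the open orbit of $V^*$, then $(0,\xi)$ is regular, and $\mu_{0,\xi}(F)$ is the fibre of $\check F$ at $\xi$ as a representation of the component group.
\item For an $A$-parameter $\psi$ we have $\mu_{f_2,e_1}(\check F)\cong\mu_{e_1,f_2}(F)\otimes\chi_\psi$.
\end{enumerate}
\end{corollary}
\begin{proof}
Every component of an algebraic group contains an element of finite order, so Proposition \ref{prop:fourier} determines the characters. In (1) we have $\delta=0$.

For (2), we compute the contribution to $\delta(1)$ of a summand $\mathrm{Sym}^a\boxtimes\mathrm{Sym}^b$ fixed by $W$. It is zero unless $a\equiv b\bmod 2$. In that case put $m=\min(a,b)$. The summand meets $\g_0$ in dimension $m+1$. It meets $V$ in dimension $m+1$ if $a\ne b$, and in dimension $m$ if $a=b$. On its intersection with $\g_0$, the kernel of $\ad e_1$ is a line if $a\le b$ and is zero otherwise. The kernel of $\ad f_2$ is a line if $a\ge b$ and is zero otherwise. In every case the contribution is $m$. Thus
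\[
\delta(g)\equiv\sum_{a,b\ \mathrm{odd}}\dim U_{a,b}^g\pmod 2.
\]
Finally, $\det(g\mid U)=(-1)^{\dim U-\dim U^g}$ for an orthogonal representation $U$.
\end{proof}

\section{Integration Along a Slodowy Slice}\label{sec:slice}

Let $(\mathbf G,s)$ and $(\mathbf Q,t)$ be graded data with $\mathbf Q\subset\mathbf G$. Let $\gamma:\SL_2\to\mathbf G$ commute with $\mathbf Q$ and $t$, and suppose $s=t\gamma(d)$. Write $(e,h,f)$ for the triple of $\gamma$, so that $e\in V$. We mark the objects attached to $(\mathbf Q,t)$ with a subscript $Q$. Then $H_Q\subset H$ and $V_Q\subset V$. Let $\fm=\fq^\perp\subset\g$, and put
\[
S'=\fm^f\cap V,\qquad S=e+V_Q+S',\qquad p:S\to V_Q,\quad p(e+y+v)=y.
\]
We identify $S$ with $V_Q\oplus S'$. It is a normal slice to $He$ at $e$, and $p$ is $H_Q$-equivariant.

For $c>0$ let $\kappa(c)=c\cdot\Ad\gamma(\mathrm{diag}(c^{-1/2},c^{1/2}))$. This action preserves every $H$-orbit and fixes $e$. It has weight $1$ on $V_Q$ and weights $\ge1$ on $S'$, so it contracts $S$ to $e$. Hence $H\times S\to V$ is smooth. For $F\in D_H^b(V)$ put
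\[
F_S=F|_S[\dim S-\dim V],\qquad\Psi_!F=p_!F_S,\qquad\Psi_*F=p_*F_S.
\]
The functor $F\mapsto F_S$ is perverse exact. Since $p$ is affine, for perverse $F$ we have
\begin{equation}\label{eq:artin}
\Psi_!F\in{}^pD^{\ge0},\qquad\Psi_*F\in{}^pD^{\le0}.
\end{equation}

\begin{definition}
A covector $\eta\in V_Q^*$ is \emph{fair} if $\ad\eta$ is injective on $S'$. A simple perverse sheaf $P$ on $V_Q$ is \emph{cofair} if $\Ss(P)$ contains a point $(y,\eta)$ with $\eta$ fair.
\end{definition}

Fairness is an open $H_Q$-invariant condition. By (M4), $P$ is cofair exactly when the dense orbit in the support of $\check P$ is fair.

\subsection{Critical Points}
Let $\Lambda_S\subset T^*S$ be the union of the conormal bundles of the strata $C\cap S$. By transversality, restriction of covectors is a homeomorphism $\Lambda|_S\to\Lambda_S$, and it is an isomorphism over each stratum. We have $\Ss(F_S)\subset\Lambda_S$. The covectors in $V^*$ that restrict to $(\eta,0)\in V_Q^*\oplus S'^*$ are those in $\eta+[f,\g]$.

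\begin{lemma}\label{lem:lie}
Let $y\in V_Q$, $\eta\in V_Q^*$, $v,v'\in S'$ and $\zeta\in[f,\g]$ satisfy
\[
[e+y+v',\zeta]+[y+v,\eta]=0.
\]
Then $\zeta=0$ and $[y,\eta]=[v,\eta]=0$. In particular, $(y,v;\eta,0)$ lies in $\Lambda_S$ if and only if $[y,\eta]=[v,\eta]=0$.
\end{lemma}
\begin{proof}
Suppose $\zeta\ne0$, and let $\zeta_m$ be its component of largest $h$-weight $m$. The $h$-weights of $y+v'$ are $\le0$, and $[y+v,\eta]$ lies in $\g^f$. So the component of weight $m+2$ of the equation gives $[e,\zeta_m]\in\g^f\cap[e,\g]=0$. Then $\zeta_m\in\g^e\cap[f,\g]=0$, a contradiction. Thus $\zeta=0$. The terms $[y,\eta]\in\fq$ and $[v,\eta]\in\fm$ now vanish separately. The last assertion is the case $v'=v$.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $(y,\eta)\in\Lambda_Q$ be regular, with $\eta$ fair. Then $(e+y,\eta)\in\Lambda$ is regular.
\end{lemma}
\begin{proof}
Put $x=e+y$. We first show that the complex
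\[
\fm_0\xrightarrow{\ d^0\ }\fm_1\oplus\fm_{-1}\xrightarrow{\ d^1\ }\fm_0,\qquad
d^0z=([z,x],[z,\eta]),\quad d^1(u,w)=[u,\eta]+[x,w],
\]
is exact in the middle. The space $K=\fm\cap\ker\ad\eta$ is stable under $\gamma$ and $\ad y$. We have $K_1=[e,K_0]\oplus(K\cap S')$, so by fairness $\ad e:K_0\to K_1$ is surjective. Then $\ad(e+cy)$ is surjective for small $c$. Conjugating by the torus of $\gamma$ shows that $\ad x:K_0\to K_1$ is surjective. Dually, $\ad x$ is injective on the degree $-1$ part of $\fm/[\eta,\fm]$.

Let $d^1(u,w)=0$. The injectivity gives $w\in[\eta,\fm_0]$, so after subtracting a coboundary we may assume $w=0$. Then $u\in K_1=[x,K_0]$, and $(u,0)$ is a coboundary.

Choose a complement $E$ to the image of $d^0$. Every point of $V\times V^*$ near $(x,\eta)$ is $H$-conjugate to a point $(e+y'+u,\eta'+w)$, with $(y',\eta')$ near $(y,\eta)$ and $(u,w)\in E$ small. Suppose this point lies in $\Lambda$. The $\fm$-component of its commutator gives
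\[
[u,\eta']+[e+y',w]=O(|u|\,|w|).
\]
Since $d^1$ is injective on $E$, this forces $(u,w)=0$. Then $(y',\eta')\in\Lambda_Q$, and regularity gives $y'\in H_Qy$. So all points of $\Lambda$ near $(x,\eta)$ lie over $Hx$.
\end{proof}

\subsection{No Critical Points at Infinity}
Choose a Hermitian norm on $S'$ for which the weight spaces of $\kappa$ are orthogonal, and let $\Sigma$ be the unit sphere. Identify $\Sigma\times\mathbb R_{>0}$ with $S'\setminus\{0\}$ by $(\omega,c)\mapsto\kappa(c^{-1})\omega$. Glue $\Sigma\times\mathbb R$ to $S'$ along this open set. The result is a manifold $B$ in which $S'$ is relatively compact, with boundary $\{c=0\}$. Let $j:S\to V_Q\times B$ be the inclusion and $\bar p:V_Q\times B\to V_Q$ the projection. Then
\[
\Psi_!F=\bar p_*j_!F_S,\qquad \Psi_*F=\bar p_*j_*F_S,
\]
and $\bar p$ is proper on the supports.

\begin{lemma}\label{lem:infinity}
Let $\eta$ be fair. If $(y,b;\eta,0)$ lies in $\Ss(j_!F_S)$ or in $\Ss(j_*F_S)$, then $b$ is the origin of $S'$.
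\end{lemma}
\begin{proof}
For $b\in S'$ this is Lemma \ref{lem:lie}. Suppose that $b=(\omega,0)$ is a boundary point.

Let $F_\Sigma$ be the restriction of $F_S$ to $V_Q\times\Sigma$. The complex $F_S$ is locally constant along the orbits of $\kappa$. So on $V_Q\times\Sigma\times\mathbb R_{>0}$ it is the pullback of $F_\Sigma$ under the submersion $(y,\omega,c)\mapsto(cy,\omega)$. By \cite[Proposition 5.4.5]{KS}, its singular support there consists exactly of the points
\begin{equation}\label{eq:ss}
\bigl(y,\omega,c;\ c\alpha,\beta,\re\langle\alpha,y\rangle\bigr)\qquad\text{with }(cy,\omega;\alpha,\beta)\in\Ss(F_\Sigma).
\end{equation}
By \cite[Theorem 6.3.1]{KS}, each covector in the singular support of either extension is a limit of sums of covectors \eqref{eq:ss} and multiples of $dc$. So there are points $(c_ny_n,\omega_n;\alpha_n,\beta_n)\in\Ss(F_\Sigma)$ with
\[
c_n\to0,\quad y_n\to y,\quad\omega_n\to\omega,\quad c_n\alpha_n\to\eta,\quad\beta_n\to0.
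\]
Multiply these covectors by $c_n$ and pass to the limit. This gives $(0,\omega;\eta,0)\in\Ss(F_\Sigma)$. Now \eqref{eq:ss} with $y=0$ and $c=1$ shows that $\Ss(F_S)$ contains the covector $(\eta,0)$ at the point $(0,\omega)\in V_Q\oplus S'$. Lemma \ref{lem:lie} gives $[\omega,\eta]=0$, which contradicts fairness.
\end{proof}

\begin{proposition}\label{prop:clean}
Let $F$ be an equivariant perverse sheaf on $V$.
\begin{enumerate}
\item The cone of $\Psi_!F\to\Psi_*F$ has no cofair perverse constituent.
\item Let $(y,\eta)\in\Lambda_Q$ be regular, with $\eta$ fair. Then $\mu_{y,\eta}(\pH^0\Psi_!F)$ and $\mu_{e+y,\eta}(F)$ have the same dimension.
\item If moreover $y=0$, they are isomorphic as representations of the stabilizer of $\eta$ in $H_Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
The cone of $j_!F_S\to j_*F_S$ is supported on the boundary. By Lemma \ref{lem:infinity}, its singular support has no point $(y,b;\eta,0)$ with $\eta$ fair. Part (1) follows from the estimate for proper direct images \cite[Proposition 5.4.4]{KS} and (M3).

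For (2), choose a holomorphic function $u$ on $V_Q$ as in (M2) at $(y,\eta)$. By proper base change, $(R\Gamma_{\re u\ge0}\Psi_!F)_y$ is the cohomology of $\{y\}\times B$ with coefficients in $R\Gamma_{\re u\bar p\ge0}(j_!F_S)$. By Lemma \ref{lem:infinity}, these coefficients vanish away from the origin. Hence
\begin{equation}\label{eq:morse}
(R\Gamma_{\re u\ge0}\Psi_!F)_y\cong(R\Gamma_{\re up\ge0}F_S)_{e+y}.
\end{equation}
By Lemma \ref{lem:regular}, $\Lambda_S$ is the conormal bundle of a single stratum near $z=(y,0;\eta,0)$. In view of (M2), it remains to show that the graph of $d(up)$ is transverse to $\Lambda_S$ at $z$.

Let $Z\subset T^*S$ be the space of covectors vanishing on $S'$. The symplectic orthogonal of $T_zZ$ consists of the vectors that move the base point by some $v\in S'$ and fix the covector. If such a vector is tangent to $\Lambda_S$, then differentiating the commutator equation gives $[e+y,\zeta]+[v,\eta]=0$ for some $\zeta\in[f,\g]$. Lemma \ref{lem:lie} with $v'=0$ gives $[v,\eta]=0$, so $v=0$. As $\Lambda_S$ is Lagrangian, it is therefore transverse to $Z$. By Lemma \ref{lem:lie} again, $\Lambda_S\cap Z$ coincides near $z$ with $\Lambda_Q$, embedded at the origin of $S'$.

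The graph of $d(up)$ lies in $Z$. A vector tangent to this graph and to $\Lambda_S$ is thus tangent to $\Lambda_Q$ and to the graph of $du$, so it is zero. This proves (2).

If $y=0$, take $u=\eta$. Then $V_Q$ and $S$ are normal slices at $0$ and $e$, so the degree zero cohomology groups in \eqref{eq:morse} are the two microlocal stalks. Given an element of finite order fixing $\eta$, we may choose the norm on $S'$ to be invariant under it. Then \eqref{eq:morse} commutes with that element. So the characters agree, which proves (3).
\end{proof}

\section{The Functors}

\subsection{Construction and Vanishing}
We keep the setting of Section \ref{sec:slice}. Lift $F\mapsto F_S$ to graded sheaves so that it preserves weights. Then $\Psi_!$, $\Psi_*$ and the map between them lift as well. For simple $F$, the object $\Psi_!F$ has weights $\le0$ and $\Psi_*F$ has weights $\ge0$.

Let $M\in\Mod(R_Q)$. For $P\in\cP_Q$ the right $R_Q$-module $\Ext^*_{H_Q}(\LL_Q,P)$ is finitely generated and projective. For $X\in K^b(\cP_Q)$ put
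\[
T^i_M(X)=H^i\bigl(\Ext^*_{H_Q}(\LL_Q,X^\bullet)\otimes_{R_Q}M\bigr),
\]
where we forget the grading of $\Ext^*$. These spaces are finite-dimensional, and $T^i_M(X\{1\})=T^i_M(X)$. They form long exact sequences in both $X$ and $M$.

\begin{definition}
We put $\cR^i(M)=T^i_M(\Psi_!\LL)$. The algebra $R=\bigoplus_k\Hom(\LL,\LL\{k\})$ acts on it by functoriality.
\end{definition}

By Lemma \ref{lem:graded}, $\cR^i=0$ for $i<0$ and for large $i$. If $M$ is simple, then $M$ and $\cR^i(M)$ are graded, so $R^{>0}$ acts nilpotently on $\cR^i(M)$. The long exact sequences extend this to all $M$. Thus the $\cR^i$ form a $\delta$-functor $\Mod(R_Q)\to\Mod(R)$.

\begin{theorem}\label{thm:vanishing}
\begin{enumerate}
\item If $P$ is cofair, then $\cR^i(L_P)=0$ for $i\ne0$, the module $\cR^0(L_P)$ is semisimple, and $[\cR^0(L_P):L_F]=[\pH^0\Psi_!F:P]$.
\item If $(y,\eta)\in\Lambda_Q$ is regular and $\eta$ is fair, then
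\[
\cR^0\Bigl(\bigoplus_PL_P\otimes\mu_{y,\eta}(P)\Bigr)\cong\bigoplus_FL_F\otimes\mu_{e+y,\eta}(F).
\]
\item Let $\eta$ be fair and in the open orbit of $V_Q^*$. Let $P_\rho$ be the simple sheaf whose Fourier transform is $\mathrm{IC}(H_Q\eta,\rho)$. Then $[\cR^0(L_{P_\rho}):L_F]=[\mu_{e,\eta}(F):\rho]$.
\end{enumerate}
\end{theorem}
\begin{proof}
For a minimal complex $X^\bullet$, the complex defining $T^j_{L_P}(X)$ has zero differential. So $T^j_{L_P}(X)$ is a graded space that counts the summands $P\{k\}$ of $X^j$.

By Proposition \ref{prop:clean}(1) and Lemma \ref{lem:minimal}, the functors $T^j_{L_P}$ vanish on the cone of $\Psi_!F\to\Psi_*F$. So $P\{k\}$ occurs in degree $j$ equally often in the minimal complexes of $\Psi_!F$ and $\Psi_*F$. If it occurs, the weight bounds give both $j\ge0$ and $j\le0$. By \eqref{eq:artin} and Lemma \ref{lem:minimal}, we also have both $j-k\ge0$ and $j-k\le0$. Hence $j=k=0$.

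This proves the vanishing. The graded module $\cR^0(L_P)$ lies in a single degree, so $R^{>0}$ acts on it by zero and it is semisimple. Lemma \ref{lem:minimal} gives the multiplicities. This proves (1).

Every $P$ that contributes to the left side of (2) is cofair. By (1) and (M1), the multiplicity of $L_F$ there is $\dim\mu_{y,\eta}(\pH^0\Psi_!F)$. So (2) follows from Proposition \ref{prop:clean}(2).

For (3), Corollary \ref{cor:fourier}(1) shows that $\mu_{0,\eta}$ sends each $P_\rho$ to $\rho$ and kills the other simple sheaves. Now apply Proposition \ref{prop:clean}(3).
\end{proof}

\begin{remark}
Some hypothesis is needed in (1). Take $\mathbf G=\SL_2$, let $\mathbf Q$ be the diagonal torus, let $\gamma$ be trivial, and let $t=d$. Then $V$ is a line and $V_Q=0$. The image of the simple module is $H_c^*(V,\LL)$, which is not semisimple because the Gysin map from the origin acts non-trivially.
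\end{remark}

\subsection{Standard Modules}
Now let $\eta\in V_Q^*$ be arbitrary. Choose $\gamma_\eta:\SL_2\to\mathbf Q$ with lowering operator $\eta$ such that $t=t_0\nu\gamma_\eta(d)$. Here $t_0$ is compact, $\nu$ is hyperbolic, and they commute with each other and with $\gamma_\eta$. Choose a cocharacter $\lambda$ of $H_Q$ fixing $\eta$, whose weights on $\g$ are positive, zero or negative where the eigenvalues of $\nu$ are $<1$, $=1$ or $>1$ respectively. In our applications $\nu\in\mathbf Q$, and we take $\lambda$ in the torus generated by $\nu$.

On $V_Q\oplus S'$ the eigenvalues of $t$ are $\le q^{-1}$. On $\ker\ad\eta$ the eigenvalues of $\gamma_\eta(d)$ are $\ge1$. Therefore
\begin{equation}\label{eq:positive}
(V_Q\oplus S')\cap\ker\ad\eta\ \subset\ S_{>0},
\end{equation}
where subscripts now refer to the weights of $\lambda$. We mark the objects attached to the centralizers of $\lambda$ in $\mathbf G$ and $\mathbf Q$ with a superscript $\lambda$. By \eqref{eq:positive}, $\eta$ is fair for these centralizers, and its orbit in $(V_Q^\lambda)^*$ is open. Its stabilizers in $H_Q$ and $H_Q^\lambda$ have a common Levi factor, hence the same component group $A$.

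Let $\mathcal A$ be an Artin--Schreier sheaf on the affine line. For $\rho\in\Irr(A)$ put
\[
E(X)=R\Gamma_c(V_Q,X\otimes\eta^*\mathcal A),\qquad
\nabla(\eta,\rho)=\Hom_A(\rho,H^*E(\LL_Q))\in\Mod(R_Q).
\]
Up to shift, $E(X)$ is the stalk at $\eta$ of the Fourier--Deligne transform of $X$. Like the stalk of the topological Fourier transform, it is isomorphic to the vanishing cycles at $0$ of the monodromic complex $\eta_!X$ on the line \cite{Bry}. In particular,
\begin{equation}\label{eq:nabla}
[\nabla(\eta,\rho):L_P]=[H^*(\check P)_\eta:\rho].
\end{equation}

\begin{theorem}\label{thm:standard}
We have $\cR^i(\nabla(\eta,\rho))=0$ for $i\ne0$. Let $P_\rho$ be the sheaf on $V_Q^\lambda$ given by Theorem \ref{thm:vanishing}(3). Then
\[
[\cR^0(\nabla(\eta,\rho)):L_F]=\sum_{F'}[\Res F:F']\,[\cR^{\lambda,0}(L_{P_\rho}):L_{F'}].
\]
\end{theorem}
\begin{proof}
Regard $\eta$ as a function on $S$, and write $S\xleftarrow{i}S_{\ge0}\xrightarrow{r}S^\lambda$. We claim that restriction gives an isomorphism
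\begin{equation}\label{eq:restrict}
E(\Psi_!F)=R\Gamma_c(S,F_S\otimes\eta^*\mathcal A)\longrightarrow R\Gamma_c(S_{\ge0},F_S\otimes\eta^*\mathcal A).
\end{equation}
Equivalently, $\eta_!F_S\to\eta_!i^*F_S$ induces an isomorphism on vanishing cycles at $0$. This can be checked over $\mathbb C$.

Write $\varphi$ for vanishing cycles. The function $\eta$ is homogeneous of positive weight for the contracting action $\kappa$. So for a $\kappa$-monodromic complex $K$ on $S$, $S_{\ge0}$ or $S^\lambda$, the canonical map $\eta_!\varphi K\to\varphi\eta_!K$ is an isomorphism. Indeed, contraction identifies both sides of the Verdier dual map with the stalk at the origin of the vanishing cycles of the dual of $K$. The map in question is thereby identified with the composition
\[
R\Gamma_c(\varphi F_S)\longrightarrow R\Gamma_c(r_!i^*\varphi F_S)\longrightarrow R\Gamma_c(\varphi\, r_!i^*F_S).
\]
By Lemma \ref{lem:lie} and \eqref{eq:positive}, $\varphi F_S$ is supported in $S_{\ge0}$, so the first arrow is an isomorphism. The second is an isomorphism because hyperbolic restriction commutes with vanishing cycles. This proves the claim.

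The map $H\times S\to V$ is smooth, and it is $\lambda$-equivariant when $\lambda$ acts on $H$ by conjugation. Hence $r_!i^*F_S$ agrees with $(\Res F)_{S^\lambda}$ up to some shift $\{k\}$. Up to the same shift, \eqref{eq:restrict} gives an $A$-equivariant isomorphism of graded complexes
\[
E(\Psi_!F)\cong E^\lambda(\Psi^\lambda_!\Res F).
\]
The Fourier--Deligne transform of a simple equivariant sheaf is simple, equivariant and pure, so its stalks are pure. Thus $E$ and $E^\lambda$ preserve weight zero, and they commute with weight complexes. Taking $\rho$-isotypic parts, we obtain
\[
T^i_{\nabla(\eta,\rho)}(\Psi_!F)\cong T^i_{\nabla^\lambda(\eta,\rho)}(\Psi_!^\lambda\Res F)\qquad\text{for all } i.
\]
Since the orbit of $\eta$ in $(V_Q^\lambda)^*$ is open, \eqref{eq:nabla} gives $\nabla^\lambda(\eta,\rho)=L_{P_\rho}$. Also $\Res F$ is a sum of objects $F'\{k\}$ with $F'$ simple. Both assertions now follow from Theorem \ref{thm:vanishing}(1).
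\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proofA}

\begin{lemma}\label{lem:factor}
Let $\psi$ be a unipotent $A$-parameter, let $\gamma$ be one of its two $\SL_2$ factors, and let $Q^\vee=Z_{G^\vee}(\gamma)^\circ$. There are an unramified group $Q$ with this dual group and a homomorphism \eqref{eq:iota} extending $\gamma$, such that the rest of $\psi$ factors through a bounded parameter of $Q$.
\end{lemma}
\begin{proof}
The elements of $Z_{\LG}(\gamma)$ that preserve a pinning of $Q^\vee$ form an algebraic subgroup meeting every component. So the component of $\psi(\Fr)$ contains such an element $n$ of finite order. Let $Q$ be the unramified group for which Frobenius acts on $Q^\vee$ by $n$, and put $\iota(\Fr)=n$.
\end{proof}

Given $\iota$, we identify $t$ with its image in $\LG$ and apply the construction to $(G^\vee,s)$, $(Q^\vee,t)$ and $\gamma=\iota|_{\SL_2}$. By Theorem \ref{thm:llc} this gives functors $\cR^i:\Rep_t(Q)\to\Rep_s(G)$.

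\begin{proof}[Proof of Theorem \ref{thm:B}]
Here $e=e_1$. Take $\eta=f_2$. Then $\nu=1$, so by \eqref{eq:positive} the covector $\eta$ is fair and its orbit is open. Corollary \ref{cor:fourier}(1) shows that the packet of $\psi_Q$ consists of the representations attached to the sheaves $P_\rho$. Now apply Theorem \ref{thm:vanishing}(1) and (3).
\end{proof}

The construction also applies to $(G^\vee,s^{-1})$, $(Q^\vee,t^{-1})$ and the triple $(f,-h,e)$. Call the resulting functors $\cR^i_-$, and define
\[
\Theta^i=\mathsf F^{-1}\circ\cR^i_-\circ\mathsf F:\Rep_t(Q)\longrightarrow\Rep_s(G).
\]

\begin{proof}[Proof of Theorem \ref{thm:A}]
The covectors for $\cR_-$ are the elements $N\in V_Q$. Such an $N$ is fair when $\ad N$ is injective on $\fm^e\cap\g_{-1}$. On $U_a$ tensored with the highest weight line of $\mathrm{Sym}^a$, the element $s$ acts by $q^{-a/2}t$. So $N$ is fair exactly when, for every $a$, the number $q^{1+a/2}$ is not an eigenvalue of $t$ on $U_a^N$. By \eqref{eq:L}, this says that $\phi=(t,N)$ is fair. Hence $\pi_P$ is fair if and only if $\check P$ is cofair. Part (1) now follows from Theorem \ref{thm:vanishing}(1).

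For (2), the sheaf of each constituent of $\Pi_\phi^{mic}$ has $N$ in its support, so the constituent is fair by openness. Choose a regular point $(N,\xi)\in\Lambda_Q$. By Lemma \ref{lem:regular}, the point $(N,f+\xi)\in\Lambda$ is regular. Apply Theorem \ref{thm:vanishing}(2) to $\cR_-$ at $(\xi,N)$, and use (M4) on both sides.

For (3), the orbit of $N$ is open, $e_1=N$ and $f_2=f$. By Theorem \ref{thm:vanishing}(3), the multiplicity of $\pi_F$ in $\Theta^0(\pi(\phi,\rho))$ is $[\mu_{f_2,e_1}(\check F):\rho]$. By Corollary \ref{cor:fourier}(2), this equals $[\rho_\psi(\pi_F)\otimes\chi_\psi:\rho]$.

For (4), let $(\phi,\rho)$ be the parameter of $\tau$, and take $\eta=N$. The centralizer of $\lambda$ is then that of the Langlands exponent, and $\tau$ is fair by \eqref{eq:positive}. By \eqref{eq:nabla} and Theorem \ref{thm:llc}, the module $\mathsf F^{-1}\nabla(N,\rho)$ has the same composition factors as $I(\phi,\rho)$. The Fourier transform commutes with $\Res$. So Theorem \ref{thm:standard} shows that the multiplicity of $\pi_F$ on the left side of (4) is
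\[
\sum_{F'}[\Res F:F']\,[\Theta_M^0(\tau):\pi_{F'}].
\]
By Lemma \ref{lem:res}, this is its multiplicity on the right side.
\end{proof}

\section{The Hiraga Conjecture with Characters}\label{sec:hiraga}

Let $G$ be simple, adjoint and unramified, with the correspondence normalized as in \cite{AO}. Write $s=s_cs_h$ for the decomposition into compact and hyperbolic parts. The group $J=Z_{G^\vee}(s_c)$ is connected, it contains $H$, and its Lie algebra contains $V$ and $V^*$. Let $\tau$ be the conjugation of $J$ with respect to a compact real form such that $\tau(s_h)=s_h^{-1}$. Then $\tau$ maps $V^*$ to $V$.

We use \cite[Theorem A(2)]{AO}, which states that if $\pi$ corresponds to $F$, then $\hat\pi$ corresponds to $\tau_*\check F$. All compact forms of $J$ are conjugate, so we may choose $\tau$ to suit $\psi$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Here $s_c=\psi(\Fr)$ and $s_h=\psi(1,d,d)$. Let $K_\psi$ be a maximal compact subgroup of $Z_{G^\vee}(\psi)$. It surjects onto $A_\psi$. Choose a compact form of $J$ containing $K_\psi\cdot\psi(\mathrm{SU}_2\times\mathrm{SU}_2)$. Then $\tau(s_h)=s_h^{-1}$, $\tau(e_i)=-f_i$, and $\tau$ fixes $K_\psi$ pointwise.

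The map $\tau$ preserves orbits, normal slices and the real part of the Killing form. Microlocal stalks are defined using only these data. So, as representations of $K_\psi$,
\[
\rho_{\psi^t}(\hat\pi)=\mu_{e_2,f_1}(\tau_*\check F)\cong\mu_{-f_2,-e_1}(\check F)\cong\mu_{f_2,e_1}(\check F),
\]
where the last step is (M1). Corollary \ref{cor:fourier}(2) completes the proof.
\end{proof}

\begin{remark}
The twist can be non-trivial. Let $\psi$ be trivial on $W$ and given by the commuting long and short root $\SL_2$'s in $G_2$. Then
\[
\g^\vee=(\mathrm{Sym}^2\boxtimes1)\oplus(1\boxtimes\mathrm{Sym}^2)\oplus(\mathrm{Sym}^1\boxtimes\mathrm{Sym}^3),
\]
and $A_\psi=\mathbb Z/2\mathbb Z$ acts by $-1$ on the last summand. So $\chi_\psi$ is the sign character.
\end{remark}

\end{document}
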